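\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hT}{\widehat{\mathcal{T}}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sK}{\mathsf{K}}
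\newcommand{\sB}{\mathsf{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Res}{Res}

\title{Completeness of Virasoro conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Virasoro conformal blocks of central charge $c>25$ are complete, for every genus, number of marked points and pants decomposition. Any holomorphic function on Teichm\"uller space which is square-integrable, for a weight with suitable growth at the cusp, is a superposition of blocks in a unique way, and the expansion converges on the whole Teichm\"uller space. This covers all the states of the K\"ahler quantisation of the Teichm\"uller space of a closed surface. We also construct positive measures on Teichm\"uller space for which the blocks are orthogonal, by gluing pairs of pants with SLE welding homeomorphisms. The main tool is a Peter--Weyl theorem for the semigroup of annuli.
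\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

H.~Verlinde \cite{Ver90} proposed that the quantisation of Teichm\"uller space, viewed as a K\"ahler manifold, is the space of Virasoro conformal blocks. The states of the quantisation are \emph{all} the square-integrable holomorphic sections of a line bundle, whereas the blocks are particular sections, obtained by sewing Verma modules along a pants decomposition. The proposal therefore requires the blocks to be complete. Completeness is implicit in a conjecture of Teschner \cite[Conjecture 5.1]{Tes03}, who later asked how the sewn blocks compare with the set of all solutions of the Ward identities \cite[Section 6.6]{Tes08}. It is also a premise of Virasoro TQFT \cite{CEZ23,Ebe23}. The blocks have now been constructed rigorously \cite{GKRV21,BGKRX26}, but these works do not determine which sections they span. We answer this question for $c>25$. Our method is Weyl's unitary trick, with the law of the SLE welding homeomorphism in the role of Haar measure on the group of circle diffeomorphisms.

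\subsection{Background}

We work with parameters
\[c=1+6Q^2>25,\qquad Q=\frac\gamma2+\frac2\gamma,\qquad\kappa=\gamma^2\in(0,4).\]
We fix a surface of genus $g$ with marked points $p_1,\dots,p_m$, carrying weights $\Delta_1,\dots,\Delta_m\in\C$, and assume that $n:=3g-3+m\geq1$. We also fix a pants decomposition $\Gamma$, with curves labelled by $e=1,\dots,n$. Each curve has two \emph{sides} $s=(e,1),(e,2)$. Each pair of pants has three \emph{ends}, which are sides or marked points.

\textbf{Teichm\"uller space and its cusp.}
Let $\cT$ be the Teichm\"uller space. The Dehn twists $T_1,\dots,T_n$ along $\Gamma$ generate a free action of $\Z^n$. Adding to $\cT/\Z^n$ the stable curves in which some curves of $\Gamma$ are pinched, one obtains a complex manifold $\hT$ carrying a universal family of $\Gamma$-marked stable curves \cite{HK14}. The locus $D_e$ where the curve $e$ is pinched is a connected smooth hypersurface. These hypersurfaces cross normally and have a single common point, the \emph{cusp} $o$. We set $D=\bigcup_eD_e$ and fix a smooth positive volume form $\dd V$ on $\hT$.

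Lemma \ref{L:chi} provides holomorphic functions $\chi_e$ on $\hT$ with divisor $D_e$. We fix their logarithms on $\cT$, and orient the twists so that $\chi^h:=\prod_e\chi_e^{h_e}$ satisfies $\chi^h\circ T_e=e^{2\pi ih_e}\chi^h$. The space of holomorphic functions on $\cT$ \emph{with exponent $h$} is
\[\cO_h:=\chi^h\,\cO(\hT).\]

\textbf{Conformal blocks.}
Represent each pair of pants by a Riemann sphere with its ends at $-1,0,1$. A \emph{pants system} $Y$ consists of a univalent chart $\varphi_s:R\D\to\hat\C$ centred at each side $s$, for some $R>1$. On each sphere, the images of the charts must be disjoint and avoid the marked points. For $q\in\D^n$, identifying $\varphi_{e,1}(z)$ with $\varphi_{e,2}(w)$ when $zw=q_e$ gives the plumbed surface $\Sigma_Y(q)\in\hT$. The map $\Sigma_Y$ is holomorphic, sends $0$ to $o$, and is a local biholomorphism there.

Let $V_h$ be the Verma module with central charge $c$ and weight $h>0$. It is irreducible and unitary \cite{KR87}. Sums over vectors $u$ will run over a real orthonormal basis of homogeneous vectors, and $|u|$ is the level of $u$. For $h\in[1,\infty)^n$, the tensor product of the three-point vertices of the pants (Section \ref{SS:vertices}) is a linear form $\sV_{Y,h}$ on $\bigotimes_e(V_{h_e}\otimes V_{h_e})$. The sewing series of \cite{BPZ84} is
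\[\cF_{Y,h}(q)=\sum_{u_1,\dots,u_n}\sV_{Y,h}(u_1\otimes u_1\otimes\dots\otimes u_n\otimes u_n)\prod_eq_e^{h_e+|u_e|}.\]
We normalise $\sV_{Y,h}$ so that $\cF_{Y,h}$ and $\chi^h\circ\Sigma_Y$ have the same leading term.

Because of the conformal anomaly, this series is a section of a line bundle \cite{FS87}. We trivialise the bundle by means of a function $\Omega_Y$ which has no zeros and does not depend on $h$. It is the $c$-th power of the partition function of a chiral free boson, times a Jacobian factor at the marked points; see \eqref{E:Omega}. The \emph{conformal block} is the formal series $F_h\in\chi^h\C[[\chi_1,\dots,\chi_n]]$ defined by
\begin{equation}\label{E:block}
\Omega_Y(q)\,F_h(\Sigma_Y(q))=\cF_{Y,h}(q).
\end{equation}
It does not depend on $Y$ (Proposition \ref{P:formal}).

\textbf{Annuli and SLE weldings.}
Let $\cA$ be the set of triples $A=(q,f_1,f_2)$ such that $q\in\C$, the functions
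\[f_1(z)=z+\sum_{j\geq1}a_jz^{j+1},\qquad f_2(z)=z+\sum_{j\geq1}b_jz^{j+1}\]
are univalent in $\D$, and $qf_1(z)f_2(w)\neq1$ on $\D^2$. For $q\neq0$, the last condition says that the charts $\psi_1:=qf_1$ and $\psi_2:=1/f_2$ have disjoint images. The region between them is a possibly degenerate annulus with parametrised boundary, so $\cA$ is a compactification of the Neretin--Segal semigroup \cite{Ner90,Seg04}. The \emph{round} annulus $(q,\id,\id)$ is denoted simply by $q$.

The SLE$_\kappa$ loop measure \cite{Zha21}, restricted to loops separating $0$ from $\infty$, induces a probability measure on loops modulo dilations. Sample such a loop and uniformise its two sides by maps $\psi_1,\psi_2$ sending $0$ to $0$ and $\infty$ respectively, precomposed with independent uniform rotations. After a complex dilation, this is an element of $\cA$, whose law we call $\nu$. By conformal removability \cite{JS00,RS05}, it is determined by the \emph{welding homeomorphism} $\mathsf w=1/(\psi_2^{-1}\circ\psi_1)$ of the unit circle. By M\"obius invariance of the loop measure, $\nu$ is symmetric in $f_1$ and $f_2$.

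\subsection{Completeness}

Since $F_h=\chi^h(1+\cdots)$, every element of $\cO_h$ has a formal expansion in the blocks $F_{h+k}$, $k\in\N^n$. Our first result is that this expansion converges everywhere, as a Taylor series does on a polydisc.

\begin{theorem}\label{T:basis}
Let $h\in[1,\infty)^n$. The series $F_h$ defines an element of $\cO_h$. Every $G\in\cO_h$ has a unique expansion
\[G=\sum_{k\in\N^n}c_kF_{h+k}\]
converging absolutely and locally uniformly on $\cT$.
\end{theorem}

Square-integrable functions on $\cT$ are not eigenfunctions of the twists, so their expansions involve a continuum of weights.

\begin{definition}
Let $h_0\geq1$. A $\Z^n$-invariant measure on $\cT$ is \emph{$h_0$-admissible} if the induced measure on $\cT/\Z^n$ dominates a positive multiple of $\dd V$ near every point, and a positive multiple of $|\chi_1\cdots\chi_n|^{-2h_0-2}\dd V$ near $o$.
\end{definition}

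\begin{theorem}\label{T:complete}
Let $\sigma$ be $h_0$-admissible and let $G\in L^2(\cT,\sigma)$ be holomorphic. There is a measurable function $\hat G$, unique up to null sets, such that
\[G=\int_{[h_0,\infty)^n}\hat G(h)F_h\,\dd h,\]
the integral converging absolutely and locally uniformly on $\cT$.
\end{theorem}

The value $h_0=Q^2/4=(c-1)/24$ gives the spectrum of Liouville theory. For almost every $h$ in that spectrum, and under the Seiberg bounds, convergence of the sewing series is due to Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV21}. The closest earlier work is that of Baverez, Guillarmou, Kupiainen, Rhodes and Xie \cite{BGKRX26}, who extend these blocks to $\cT$ and construct the projective unitary action of the mapping class group. Their Hilbert space is by definition an $L^2$-space of coefficients $\hat G$, and they show that $\hat G\mapsto G$ is injective on it. Theorems \ref{T:basis} and \ref{T:complete} concern the range of this map. We prove the convergence of $F_h$ along the way, since we need it for every $h$.

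To apply this to K\"ahler quantisation, suppose that $m=0$. Let $\tau$ be the period matrix in a symplectic basis whose $a$-cycles span the homology classes of $\Gamma$, and set
\[\dd\sigma_{h_0}:=(\det\operatorname{Im}\tau)^{c/2}\,({\det}'\Delta_{\rm hyp})^{-12h_0}\,\dd V_{\rm WP}.\]
Here $\Delta_{\rm hyp}$ is the hyperbolic Laplacian and $\dd V_{\rm WP}$ is the Weil--Petersson volume. The norm of $L^2(\sigma_{h_0})$ is a mapping class group invariant norm on sections of the $(c/2)$-th power of the Hodge line. For $h_0=c/24$, it is the one given by the Quillen metric.

\begin{corollary}
Let $m=0$ and $h_0>1$. Every holomorphic $G\in L^2(\cT,\sigma_{h_0})$ is, in a unique way, a superposition of the blocks $F_h$ with $h\in[h_0,\infty)^n$.
\end{corollary}

\begin{proof}[Proof, assuming Theorem \ref{T:complete}]
Near $o$, the function $\det\operatorname{Im}\tau$ is bounded below, ${\det}'\Delta_{\rm hyp}\leq|\chi_1\cdots\chi_n|^{1/6+o(1)}$ by \cite{Wol87}, and $\dd V_{\rm WP}=|\chi_1\cdots\chi_n|^{-2+o(1)}\dd V$ by \cite{Mas76}. Thus $\sigma_{h_0}$ is $h_1$-admissible for all $h_1\in[1,h_0)$. By uniqueness, $\hat G$ does not depend on $h_1$, so it vanishes almost everywhere outside $[h_0,\infty)^n$.
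\end{proof}

\subsection{A Peter--Weyl theorem for annuli}

Let $h\geq1$ be a single weight and $u,u'\in V_h$. The \emph{matrix coefficient} $M_{u,u'}(A)$ is the two-point vertex of the sphere with charts $\psi_1,\psi_2$, equal to $(u',q^{L_0}u)$ on round annuli (Section \ref{SS:vertices}). It belongs to
\[\cP_h:=q^h\,\C[q,a_1,a_2,\dots,b_1,b_2,\dots].\]
Products $\Phi\overline\Psi$ of elements of $\cP_h$ are single-valued functions on $\cA$.

\begin{theorem}\label{T:schur}
For $h\geq1$, the matrix coefficients define an isomorphism $\bigoplus_{k\in\N}V_{h+k}\otimes V_{h+k}\to\cP_h$. The summands are orthogonal in $L^2(|q|^{-2}\nu)$. On $V_h\otimes V_h$, the scalar product of $L^2(|q|^{-2}\nu)$ is $1/d(h)$ times the Shapovalov product, where
\begin{equation}\label{E:d}
d(h)=\frac{\pi(1-\kappa/4)}{\sin(\pi(1-\kappa/4))}\,\frac{\sinh(\pi\gamma P/2)}{\pi\gamma P/2},\qquad h=\frac{Q^2+P^2}4.
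\end{equation}
\end{theorem}

Kirillov and Yuriev \cite{KY88} realised Virasoro modules on polynomials in the coefficients of a univalent function, and Airault and Malliavin \cite{AM01} asked for measures making this action unitary. The link with SLE loops was developed in \cite{CP14,BJ24,GQW24}. The Virasoro operators attached to the welding measure appear in \cite{BJ25,CLE26}, and the one-sided polynomial modules with integer weights in \cite[Section 8.3]{Cai26}. Theorem \ref{T:schur} is a short consequence of two earlier results: the integration by parts formula of Baverez and Jego \cite{BJ25}, and the law of $|q|$ computed by Ang, Cai, Sun and Wu \cite{ACSW24}. Our main contribution is to transfer it to Teichm\"uller space.

\subsection{The scalar product}

Arbitrary annuli $A=(A_1,\dots,A_n)\in\cA^n$ can be inserted between the pants of $Y$, so that $\Sigma_Y$ and $\Omega_Y$ extend from $\D^n$ to $\cA^n$ (Section \ref{SS:annuli}). Under $\nu^{\otimes n}$, the surface $\Sigma_Y(A)$ is obtained by gluing the pants with independent SLE weldings. We define
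\[\mu_Y:=(\Sigma_Y)_*\big(|\Omega_Y|^2\,|q_1\cdots q_n|^{-2}\,\nu^{\otimes n}\big),\qquad N_Y(h):=\frac{\|\sV_{Y,h}\|^2}{d(h_1)\cdots d(h_n)},\]
where $\|\cdot\|$ is the Hilbert--Schmidt norm. The measure $\mu_Y$ lives on $\cT/\Z^n$, and we use the same notation for its invariant lift to $\cT$.

\begin{theorem}\label{T:product}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For all $Y$ and $h\in[1,\infty)^n$, we have $0<N_Y(h)<\infty$. The blocks $F_{h+k}$, $k\in\N^n$, are orthogonal in $L^2(\cT/\Z^n,\mu_Y)$, and the coefficients in Theorem \ref{T:basis} are
\[c_k=\frac1{N_Y(h+k)}\int_{\cT/\Z^n}G\,\overline{F_{h+k}}\,\dd\mu_Y.\]
\item For all $Y$ and all $G$ as in Theorem \ref{T:complete},
\begin{equation}\label{E:plancherel}
\int_\cT|G|^2\dd\mu_Y=\int|\hat G(h)|^2N_Y(h)\,\dd h,
\end{equation}
and both sides are finite.
\item Let $h_0\geq1$. There are an $h_0$-admissible Radon measure $\sigma$, which is a mixture of the measures $\mu_Y$, and a function $0<N<\infty$, such that $G\mapsto\hat G$ is a unitary map from the holomorphic functions in $L^2(\cT,\sigma)$ onto $L^2((h_0,\infty)^n,N(h)\dd h)$.
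\end{enumerate}
\end{theorem}

With $h_0=Q^2/4$, part (iii) exhibits the Liouville blocks as a complete orthogonal system in a Bergman space of $\cT$. Our measures depend on $\Gamma$. The conjectures of \cite{Ver90,Tes03,CEZ23} go further: they predict a mapping class group invariant weight for which $1/N$ is the DOZZ density, and \cite{CEZ23} expresses this weight through timelike Liouville theory. We do not prove that formula. Theorem \ref{T:complete} applies to every admissible weight, so completeness does not depend on it.

\subsection{Notations}

We use $\N=\{0,1,\dots\}$, $\D^\times=\D\setminus\{0\}$, $|h|=\sum_eh_e$, and the following.

\noindent $\cS f$: Schwarzian derivative of $f$.

\noindent $L(X)=\sum_jX_jL_j$, for a vector field $X=\sum_jX_jz^{j+1}\partial_z$.

\noindent $L^{(s)}$: the operator $L$ acting on the tensor factor $s$.

\noindent $\|G\|_Y$: norm of $G$ in $L^2(\cT/\Z^n,\mu_Y)$.

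\section{Setup and preliminary results}

\subsection{Vertices}\label{SS:vertices}

Consider a sphere with charts $\varphi_s$ centred at distinct points, each carrying a Virasoro module $W_s$ of central charge $c$, and with further marked points $p_i$ of weights $\Delta_i$. A \emph{vertex} is a linear form $\sV$ on $\bigotimes_sW_s$ satisfying the Ward identity
\begin{equation}\label{E:ward}
\sum_s\sV\circ L^{(s)}(\varphi_s^*\xi)=\Big(\frac c{12}\sum_s\Res_0(\varphi_s^*\xi\cdot\cS\varphi_s)-\sum_i\Delta_i\xi'(p_i)\Big)\sV
\end{equation}
for all rational vector fields $\xi$ which vanish at the marked points and have poles only at the centres of the charts. We use three standard facts \cite{BPZ84,Hua97,FBZ04}.

\begin{enumerate}[label=(V\arabic*),leftmargin=*]
\item If there are three points in total and the $W_s$ are Verma modules, there is exactly one vertex with a prescribed value on the product of the highest weight vectors.
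\item The operators $L_j$, $j\geq0$, integrate to an action of the changes of chart, which transports vertices to vertices. Infinitesimally, if $\delta\varphi_s=\varphi_s'X_s$ with $X_s$ holomorphic and $X_s(0)=0$, then $\delta\sV=\sum_s\sV\circ L^{(s)}(X_s)$.
\item Define the Grunsky matrix $\sK$ of the charts by
\[\frac{\varphi_s'(z)\varphi_{s'}'(w)}{(\varphi_s(z)-\varphi_{s'}(w))^2}-\frac{\delta_{ss'}}{(z-w)^2}=\sum_{j,l\geq1}\sqrt{jl}\,\sK_{sj,s'l}\,z^{j-1}w^{l-1}.\]
Let each $W_s$ be the Fock space $\C[J_{-1},J_{-2},\dots]$, with its Virasoro action of central charge $1$. Wick's rule, with pairing $\sK$ between the variables $J^{(s)}_{-j}/\sqrt j$, defines a vertex with $c=1$ and $\Delta_i=0$. It depends on the charts as in (V2).
\end{enumerate}

If the charts are univalent on $\D$ with disjoint images, then $\|\sK\|_{\ell^2\to\ell^2}\leq1$. This is the Grunsky inequality: $\sK$ represents a compression of the Beurling transform, which is an isometry of $L^2(\C)$ \cite{BS51}.

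The bilinear Shapovalov form is a vertex on $V_h\otimes V_h$ for the charts $z$ and $1/z$. We define $M_{u,u'}(A)$ by transporting it to the charts $\psi_1,\psi_2$ with (V2). Since the $L_j$ with $j>0$ lower the level, $M_{u,u'}\in\cP_h$. On the highest weight vectors, $M=q^h$.

\subsection{Holomorphic functions on $\hT$}

We will use the following principle several times. It holds for functions, for sections of line bundles, and for functions with values in a Hilbert space.

\begin{lemma}\label{L:extend}
A holomorphic function on $\hT\setminus D$ which extends holomorphically to a neighbourhood of $o$ extends holomorphically to $\hT$.
\end{lemma}

\begin{proof}
The manifold $D_e\setminus\bigcup_{e'\neq e}D_{e'}$ is connected. The set of its points across which the function extends is open and non-empty. It is also closed, by the identity theorem for the negative Laurent coefficients in a transverse coordinate. The remaining points of $D$ have codimension two.
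\end{proof}

\begin{lemma}\label{L:chi}
There are holomorphic functions $\chi_e$ on $\hT$ with divisor $D_e$. For each $i$, the cotangent line at $p_i$ has a holomorphic section $\omega_i$ over $\hT$ without zeros.
\end{lemma}

\begin{proof}
Take $Y$ with affine charts of small radii. Gluing copies of the pants along the universal cover of the dual graph of $\Gamma$ gives a Schottky uniformisation of $\Sigma_Y(q)$, with trivial group if $g=0$. Call \emph{special} the lifts of the marked points and the fixed points of non-trivial elements of the group. There is a special point at or beyond each end of each lifted pair of pants. In the coordinate of that pair of pants, it is either the marked point, or a holomorphic function of $q\in(\D^\times)^n$ with values in the corresponding disc. Hence it extends to $q\in\D^n$.

Choose a lift of the curve $e$. Choose special points $x_1,x_2$ for the other two ends on its side $1$, and $x_3,x_4$ for those on its side $2$. Set
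\[\chi_e=\frac{(x_1-x_2)(x_3-x_4)}{(x_1-x_3)(x_2-x_4)}.\]
In the coordinate $\varphi_{e,1}^{-1}$, we have $x_3=q_e/y_3$ and $x_4=q_e/y_4$. The points $x_1,x_2$ stay in disjoint compact subsets of $\hat\C\setminus\{0\}$, and so do $y_3,y_4$. Thus $\chi_e/q_e$ is holomorphic and non-zero near $q=0$. Similarly, let $\omega_i$ be the value of $\dd\log\frac{\zeta-x}{\zeta-x'}$ at a lift of $p_i$, where $x,x'$ are special points for the other two ends of its pair of pants. It is holomorphic and non-zero near $q=0$.

By quasiconformal deformation \cite{AB60}, the special points move holomorphically over $\cT$ and remain distinct. So $\chi_e$ and $\omega_i$ are holomorphic and non-zero on $\cT$. They are invariant under the twists near the cusp, hence everywhere. Apply Lemma \ref{L:extend} to $\omega_i$, to $\chi_e$ viewed as a section of $\cO(-D_e)$, and to their inverses.
\end{proof}

A \emph{cutting} of $x\in\cT/\Z^n$ is a pair $(Y,q)$ with $q\in(\D^\times)^n$ and $\Sigma_Y(q)=x$. It determines disjoint closed annuli around the curves of $\Gamma$, with round coordinates which extend analytically across their boundaries. Conversely, any such annuli give a cutting: remove them and cap the pants with discs.

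\begin{lemma}\label{L:cover}
Every $x\in\cT/\Z^n$ has a cutting $(Y,q)$ such that $\Sigma_Y$ is a local biholomorphism at $q$.
\end{lemma}

\begin{proof}
Represent $\Gamma$ by disjoint analytic curves $\gamma_e$. An analytic tangent field $X_e$ along $\gamma_e$ without zeros defines a round coordinate on a thin annulus, in which $X_e$ is a multiple of $iz\partial_z$. For the resulting cutting, the pairing of $\partial_{q_e}\Sigma_Y$ with a quadratic differential $\phi\in T_x^*\cT$ is a non-zero multiple of $\oint_{\gamma_e}\phi X_e$. The possible fields $X_e$ span all analytic fields along $\gamma_e$, so any $\phi\neq0$ pairs non-trivially with one of them. We can therefore choose $X_1,\dots,X_n$ successively so that these $n$ linear forms are independent.
\end{proof}

\begin{lemma}\label{L:descent}
Let $H$ be a formal power series at $o$. Suppose that, for every $Y$, the series $H\circ\Sigma_Y$ converges on $\D^n$. Then $H$ is the Taylor series of a holomorphic function on $\hT$.
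\end{lemma}

\begin{proof}
Write $H_Y$ for the sum of $H\circ\Sigma_Y$. The series $H$ converges on a neighbourhood $U$ of $o$. The hyperbolic length of the curve $e$ in $\Sigma_Y(q)$ is at most $2\pi^2/\log|1/q_e|$. Hence there is $\delta>0$ such that $\Sigma_Y(\delta\D^n)\subset U$ for \emph{all} $Y$, and then $H_Y=H\circ\Sigma_Y$ on $\delta\D^n$.

We claim that $H_Y(q)$ takes the same value for all cuttings of a given $x$. First consider two cuttings whose annuli are mutually disjoint. Varying the parameters of both systems of annuli gives a holomorphic family
\[\Sigma(q,q')=\Sigma_{Y(q')}(q)=\Sigma_{Y'(q)}(q').\]
The function $H_{Y(q')}(q)$ on $\D^n\times(\D^\times)^n$ is holomorphic in $q$. It is jointly holomorphic on $\delta\D^n\times(\D^\times)^n$, where it equals $H(\Sigma(q,q'))$. By Hartogs' lemma, it is jointly holomorphic everywhere. The same holds for $H_{Y'(q)}(q')$. These two functions agree when $q$ and $q'$ are small, so they agree on $(\D^\times)^{2n}$.

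Next, let $\gamma$ be a system of disjoint smooth curves representing $\Gamma$. Any two cuttings avoiding $\gamma$ are disjoint from a third one, made of thin annuli close to $\gamma$, so they give the same value. This value is locally constant when $\gamma$ moves by isotopy. Any two systems $\gamma$ are isotopic and every cutting avoids one of them, which proves the claim.

We obtain a function on $\hT\setminus D$, which is holomorphic by Lemma \ref{L:cover} and agrees with $H$ near $o$. Lemma \ref{L:extend} completes the proof.
\end{proof}

\subsection{Inserting annuli}\label{SS:annuli}

By the area theorem, $|q|\leq1$ on $\cA$, with equality only if $f_1=f_2=\id$. By Hurwitz's theorem, $\cA$ is compact for locally uniform convergence. For $t\in\overline\D^2$, set
\[t\cdot(q,f_1,f_2):=\big(t_1t_2q,\ f_1(t_1\,\cdot)/t_1,\ f_2(t_2\,\cdot)/t_2\big).\]
This action contracts $\cA$ to the round annulus $0$, and preserves $\nu$ when $|t_1|=|t_2|=1$. It gives $q,a_j,b_j$ the degrees $(1,1),(j,0),(0,j)$. On $\cA^n$, there is one parameter $t_s$ for each side.

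Let $\cA^\circ\subset\cA$ consist of the triples such that $f_1,f_2$ are $C^1$ embeddings of $\overline\D$ and $qf_1f_2\neq1$ on $\overline\D^2$. It is open in a complex affine Banach space, with the $C^1$ norm. We call a map on $\cA^n$ \emph{holomorphic} if it is continuous on $\cA^n$ and holomorphic on $(\cA^\circ)^n$. Such a function $H$ is bounded, and
\begin{equation}\label{E:taylor}
H(t\cdot A)=\sum_{\bm\in\N^{2n}}t^\bm H_\bm(A),\qquad t\in\D^{2n},
\end{equation}
where $H_\bm$ is a homogeneous polynomial of degree $\bm$ in the variables $q,a,b$. To see this, substitute the norm-convergent power series $t\mapsto t\cdot A$ in the Taylor series of $H$ at $0$. We identify $H$ with the formal series $\sum H_\bm$.

Given $Y$ and $A\in\cA^n$, choose $\rho\in(1/R,1)$. For each $e$, write $A_e=(q_e,f_1,f_2)$ and form the tube
\[\big\{(x_1,x_2)\in\C^2:\ x_1x_2=q_e,\ 1/x_1\notin f_1(\rho\overline\D),\ 1/x_2\notin f_2(\rho\overline\D)\big\}.\]
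For $q_e\neq0$, the coordinate $x_2$ identifies it with the complement of $\psi_1(\rho\overline\D)\cup\psi_2(\rho\overline\D)$. Remove the discs $\varphi_s(\overline\D)$ from the spheres. For $\rho<|z|<1$ and $l=1,2$, identify $\varphi_{e,l}(1/z)$ with the point of the tube where $1/x_l=f_l(z)$. This defines $\Sigma_Y(A)\in\hT$, and agrees with plumbing on round annuli. If $Y^t$ denotes the pants system with charts $\varphi_s(t_s\,\cdot)$, then
\begin{equation}\label{E:scale}
\Sigma_{Y^t}(A)=\Sigma_Y(t\cdot A).
\end{equation}

Let $\sK_Y$ be the direct sum of the Grunsky matrices of the pants, and $\sK_A$ that of the annuli. The entries of $\sK_A$ are polynomials in $q,a,b$. Define
\[Z_Y(A):=\det(1-\sK_Y\sK_A)^{-1/2},\qquad\Lambda_e(A):=\frac{\chi_e(\Sigma_Y(A))}{q_e}.\]
Let $w_i(A)$ be the value of $\omega_i$ at $\Sigma_Y(A)$, read in the coordinate of the sphere containing $p_i$. We scale $\omega_i$ so that $w_i(0)=1$, a condition which does not involve $Y$.

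\begin{lemma}
The map $\Sigma_Y$ is holomorphic on $\cA^n$. The functions $Z_Y$, $\Lambda_e$ and $w_i$ have holomorphic logarithms on $\cA^n$.
\end{lemma}

\begin{proof}
Over each finite-dimensional slice of $(\cA^\circ)^n$, we have constructed a holomorphic family of $\Gamma$-marked stable curves. So $\Sigma_Y$ is holomorphic on the slice, by the universal property of $\hT$. It is continuous on $(\cA^\circ)^n$, because nearby parameters give surfaces related by almost conformal maps outside small neighbourhoods of the nodes. Hence it is holomorphic on $(\cA^\circ)^n$, and so is $w_i$, which has no zeros.

The analytic subspace on which the node $e$ persists is defined by $q_e$ in our family, and by $\chi_e$ in the universal one. Thus $\Lambda_e$ is holomorphic without zeros on $(\cA^\circ)^n$. Continuity and non-vanishing on $\cA^n$ follow from $\Sigma_Y(A)=\Sigma_{Y^{1/\rho}}(\rho\cdot A)$, since $A\mapsto\rho\cdot A$ is continuous from $\cA^n$ to $(\cA^\circ)^n$. Logarithms exist because $\cA^n$ is contractible.

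By the Grunsky inequality, $\|\sK_A\|\leq1$ and $\sK_Y=\mathsf R\sK'\mathsf R$, where $\|\sK'\|\leq1$ and $\mathsf R=\mathrm{diag}(R^{-j})$. So $\log Z_Y=\sum_{l\geq1}\operatorname{tr}((\sK_Y\sK_A)^l)/(2l)$ is a uniform limit of polynomials on $\cA^n$.
\end{proof}

We choose the logarithms of $Z_Y$ and $w_i$ which vanish at $0$, and set
\begin{equation}\label{E:Omega}
\Omega_Y:=Z_Y^{\,c}\prod_iw_i^{\Delta_i}.
\end{equation}
As in \eqref{E:scale}, we have $\Omega_{Y^t}(A)=\Omega_Y(t\cdot A)$. We also fix logarithms of the $\Lambda_e$. The value of $\sV_{Y,h}$ on the highest weight vectors is then $\Lambda(0)^h$.

\subsection{Two results on SLE weldings}

The probabilistic input consists of the next two statements.

\begin{theorem}[{\cite[Theorem 1.2 and Corollary 1.3]{BJ25}}]\label{T:ibp}
Let $X$ be a Laurent polynomial vector field tangent to the unit circle, with flow $\phi_t$. Sample $A$ from $\nu$, and let $A_t$ be the annulus with welding homeomorphism $\mathsf w\circ\phi_t$. For bounded measurable $F$,
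\[\frac{\dd}{\dd t}\Big|_{t=0}\E[F(A_t)]=-2\,\E\Big[F(A)\operatorname{Re}\Res_0\Big(X\cdot\Big(\frac c{12}\cS f_1+\frac{(f_1')^2}{f_1^2}\Big)\Big)\Big].\]
\end{theorem}

This is the first-order form of the Radon--Nikodym formula for $\mathsf w\circ\phi_t$; see also \cite[Section 1.6]{Fan26} and \cite[Section 4]{CHY26}. Note that $c$ is $26$ minus the central charge of SLE$_\kappa$.

\begin{theorem}[{\cite[Theorem 1.3]{ACSW24}}]\label{T:thickness}
For $h\geq1$, we have $\E[|q|^{2h-2}]=1/d(h)$, with $d$ given by \eqref{E:d}.
\end{theorem}

In that reference, $-\log|q|$ is called the electrical thickness. For completeness of the blocks, we only need the resulting bound $d(h)\leq e^{C\sqrt h}$.

\section{Schur orthogonality: proof of Theorem \ref{T:schur}}

\subsection{The Virasoro action}

Let $A\in\cA$ with $q\neq0$, and let $X$ be a holomorphic vector field on $\{\rho<|z|<1\}$. Cauchy's formula gives a unique decomposition $(\psi_1)_*X=\xi_++\xi_-$, in which $\xi_+$ is holomorphic in $\psi_1(\D)$ and vanishes at $0$, while $\xi_-$ is holomorphic outside $\psi_1(\rho\overline\D)$ and its coefficient is bounded at $\infty$. Let $\cD^{(1)}(X)$ be the holomorphic derivative in the direction
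\begin{equation}\label{E:kirillov}
\delta\psi_1=\xi_+\circ\psi_1=\psi_1'X-\xi_-\circ\psi_1,\qquad\delta\psi_2=-\xi_-\circ\psi_2.
\end{equation}
This variation reparametrises the first boundary by $\id+\epsilon X$, and then applies the conformal map $\id-\epsilon\xi_-$ to the annulus. For a Laurent polynomial $X$, the field $\xi_-$ is rational and $\cD^{(1)}(X)$ preserves polynomials in $q,a,b$. In that case,
\begin{equation}\label{E:logq}
\cD^{(1)}(X)\log q=\xi_+'(0)=\Res_0\big(X\cdot(f_1'/f_1)^2\big).
\end{equation}
Following \cite{KY88}, we set
\[\bL^{(1)}(X):=\cD^{(1)}(X)+\frac c{12}\Res_0(X\cdot\cS f_1).\]
We write $\cD_j^{(1)},\bL_j^{(1)}$ when $X=z^{j+1}\partial_z$. These operators have degree $(-j,0)$. Exchanging $f_1$ and $f_2$, which corresponds to the M\"obius map $\zeta\mapsto q/\zeta$, defines $\cD_j^{(2)},\bL_j^{(2)}$.

\begin{lemma}\label{L:intertwine}
For all $j\in\Z$, we have $\bL_j^{(1)}M_{u,u'}=M_{L_ju,u'}$ and $\bL_j^{(2)}M_{u,u'}=M_{u,L_ju'}$. The same holds, with $c=1$, for the Fock vertex of the charts $\psi_1,\psi_2$.
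\end{lemma}

\begin{proof}
Take $X=z^{j+1}\partial_z$, and set $X_1=\psi_1^*\xi_+$ and $X_2=-\psi_2^*\xi_-$. Both are holomorphic and vanish at $0$. Since $\psi_1^*\xi_-=X-X_1$, the Ward identity \eqref{E:ward} for $\xi_-$ reads
\[M_{L_ju,u'}=M_{L(X_1)u,u'}+M_{u,L(X_2)u'}+\frac c{12}\Res_0(X\cdot\cS f_1)M_{u,u'}.\]
By (V2) and \eqref{E:kirillov}, the first two terms on the right add up to $\cD_j^{(1)}M_{u,u'}$. The second identity follows by symmetry.
\end{proof}

\subsection{Proof of Theorem \ref{T:schur}}

The modules $V_{h+k}\otimes V_{h+k}$ are irreducible and pairwise non-isomorphic over two copies of the Virasoro algebra. By Lemma \ref{L:intertwine}, the kernel of $M$ on their direct sum is a submodule. It contains none of the highest weight vectors, whose images are the $q^{h+k}$, so it is zero. In degree $(m_1,m_2)$, both the direct sum and $\cP_h$ have dimension $\sum_kp(m_1-k)p(m_2-k)$, where $p$ counts partitions. Hence $M$ is an isomorphism.

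Let $X$ and $A_t$ be as in Theorem \ref{T:ibp}, and fix $\rho<1$. For small $t$, we can reglue the sphere by $\phi_t$ along an analytic curve inside $\psi_1(\rho\D)$. This gives a map $\Theta_t(\zeta)=\zeta+O(1)$, conformal outside $\psi_1(\rho\overline\D)$ and smooth in $t$ \cite{AB60}, such that $\Theta_t\circ\psi_1\circ\phi_t$ extends to a univalent map of $\D$ fixing $0$. This extension and $\Theta_t\circ\psi_2$ are the charts of $A_t$. Differentiating shows that $\partial_t\Theta_t=-\xi_-$ at $t=0$. By the flow property, the velocity of $A_t$ is $\cD^{(1)}(X)$ for all $t$.

For $\Phi,\Psi\in\cP_h$, let $F=\Phi\overline\Psi|q|^{-2}$. Writing $\cD=\cD^{(1)}(X)$, its derivative along the flow is
\[\big(\cD\Phi\,\overline\Psi+\Phi\,\overline{\cD\Psi}-2\operatorname{Re}(\cD\log q)\,\Phi\overline\Psi\big)|q|^{-2}.\]
Since $h\geq1$, both $F$ and this derivative are bounded on $\cA$. We may therefore differentiate under the expectation in Theorem \ref{T:ibp}. By \eqref{E:logq}, the terms containing $(f_1'/f_1)^2$ cancel, and we obtain
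\[\langle\bL^{(1)}(X)\Phi,\Psi\rangle+\langle\Phi,\bL^{(1)}(X)\Psi\rangle=0\qquad\text{in }L^2(|q|^{-2}\nu).\]
Taking $X=(\alpha z^{j+1}-\bar\alpha z^{1-j})\partial_z$ with $\alpha=1,i$ shows that $\bL_j^{(1)}$ and $\bL_{-j}^{(1)}$ are adjoint on $\cP_h$. By symmetry of $\nu$, so are $\bL_j^{(2)}$ and $\bL_{-j}^{(2)}$.

These adjoint relations make the summands orthogonal. On $V_h\otimes V_h$, they force the scalar product to be the Shapovalov product times $\langle q^h,q^h\rangle$. This constant is $1/d(h)$ by Theorem \ref{T:thickness}. \qed

\section{Expansion in blocks: proof of Theorem \ref{T:basis}}

We pull functions back from $\cT$ to $\cA^n$ and expand them in matrix coefficients. We first show that each isotypic component is a single block, and then estimate these components with Theorem \ref{T:schur}.

\subsection{The formal expansion}

Fix $h\in[1,\infty)^n$. For $G=\chi^hH\in\cO_h$, set
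\[\Phi_YG:=q^h\,\Lambda^h\,\Omega_Y\cdot H\circ\Sigma_Y.\]
Up to the choice of branches, this is $\Omega_Y\cdot G\circ\Sigma_Y$. By \eqref{E:taylor}, it belongs to the completion $\widehat\cP_h$ of $\bigotimes_e\cP_{h_e}$ with respect to the degree. The definition extends to formal series $H\in\C[[\chi]]$ by substituting $\chi_e=q_e\Lambda_e$.

For a family $\bu=(u_s)$ of basis vectors, let $M_\bu(A)=\prod_eM_{u_{e,1},u_{e,2}}(A_e)$. Define
\[\Psi_{Y,h}:=\sum_\bu\sV_{Y,h}(\bu)M_\bu\in\widehat\cP_h.\]
Its restriction to round annuli is $\cF_{Y,h}$.

\begin{proposition}\label{P:formal}
The series $F_h$ in \eqref{E:block} does not depend on $Y$, and $\Phi_YF_h=\Psi_{Y,h}$.
\end{proposition}

\begin{proof}
Let $X=(X_s)$ be vector fields $X_s=\sum_jX_{s,j}z^{j+1}\partial_z$, holomorphic near $\overline\D$ except for a possible pole at $0$. The operators
\[\cD_X:=\sum_{s,j}X_{s,j}\cD^{(s)}_{-j},\qquad\bL_X:=\sum_{s,j}X_{s,j}\bL^{(s)}_{-j}\]
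are well defined on $\widehat\cP_h$. We describe them in two ways.

\emph{Algebraic description.} By Theorem \ref{T:schur}, each element of $\widehat\cP_h$ is uniquely of the form $\sum_k\sum_\bu\sB_k(\bu)M_\bu$, where $\sB_k$ is a linear form on $\bigotimes_e(V_{h_e+k_e}\otimes V_{h_e+k_e})$. The transpose of $L_{-j}$ is $L_j$. So by Lemma \ref{L:intertwine}, $\bL_X$ acts separately on each component, by
\begin{equation}\label{E:transpose}
\sB_k\longmapsto\sum_s\sB_k\circ L^{(s)}(X_s).
\end{equation}
By the formula for the pairing of two Gaussians, $Z_Y$ is the analogous contraction of the Fock vertices of the pants with those of the annuli. Hence $\bL_X$ with $c=1$ acts on $Z_Y$ by applying \eqref{E:transpose} to the Fock vertices of the pants.

\emph{Geometric description.} The gluing map at a side is $\psi\circ\iota\circ\varphi_s^{-1}$, where $\iota(z)=1/z$ and $\psi$ is the corresponding chart of the annulus. We have $\iota_*(z^{j+1}\partial_z)=-z^{1-j}\partial_z$. By \eqref{E:kirillov}, the effect of $\cD_X$ on $\Sigma_Y(A)$ is therefore that of replacing each $\varphi_s$ by $\varphi_s\circ(\id+\epsilon X_s)$ in the gluing map. This holds at the points $t\cdot A$ with $t\in(\D^\times)^{2n}$ and all $q_e\neq0$, where the series defining $\cD_X$ converges locally uniformly. Expanding in $t$, the identities below become identities of formal series. We prove them for $G\in\chi^h\C[\chi]$, and they extend degree by degree to $G\in\chi^h\C[[\chi]]$.

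\emph{Ward identities.} Let $\xi$ be a vector field as in \eqref{E:ward} on one of the spheres. Set $X_s=\varphi_s^*\xi$ for its sides and $X_s=0$ for all other sides. To first order, $\id+\epsilon\xi$ on that pair of pants, together with the identity elsewhere, is an isomorphism from the original surface to the reglued one. It fixes the marked points. Hence
\[\cD_X(G\circ\Sigma_Y)=0,\qquad\cD_Xw_i=-\xi'(p_i)w_i,\]
where $\xi=0$ on the other spheres. By (V3), the operator $\bL_X$ with $c=1$ multiplies $Z_Y$ by $\frac1{12}\sum_s\Res_0(X_s\cdot\cS\varphi_s)$. As $\cD_X$ is a derivation and $\bL_X-\cD_X$ is a multiplication operator proportional to $c$, we get
\[\bL_X\Phi_YG=\Big(\frac c{12}\sum_s\Res_0(X_s\cdot\cS\varphi_s)-\sum_i\Delta_i\xi'(p_i)\Big)\Phi_YG.\]
By \eqref{E:transpose}, each component $\sB_k$ of $\Phi_YG$ satisfies \eqref{E:ward} on every sphere. By (V1), it is a multiple of $\sV_{Y,h+k}$. Thus
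\begin{equation}\label{E:formal}
\Phi_YG=\sum_{k\in\N^n}c_k\Psi_{Y,h+k}.
\end{equation}
For $G=\chi^{h+l}$, only the indices $k\geq l$ (componentwise) occur, and $c_l=1$. The map $G\mapsto(c_k)$ is therefore bijective. In particular, there is a unique $G=\chi^h(1+\cdots)$ with $\Phi_YG=\Psi_{Y,h}$. Restricting to round annuli shows that it is the series defined by \eqref{E:block}.

\emph{Independence of $Y$.} Any two pants systems are joined by a piecewise smooth path $Y(r)$: shrink the charts, deform them to their linear parts, and interpolate between the derivatives. Along the path, write $\partial_r\varphi_s=\varphi_s'X_s$, so that $X_s$ is holomorphic and $X_s(0)=0$. We choose $\log\Lambda_e$ continuously in $r$. A change of branch is harmless, since it multiplies $\Phi_YG$ and $\Psi_{Y,h}$ by the same constant.

By the geometric description, $\partial_r$ and $\cD_X$ agree on $G\circ\Sigma_{Y(r)}$ and on $w_i$. By (V2) and (V3), $\partial_rZ_{Y(r)}=\bL_XZ_{Y(r)}$ with $c=1$. Consequently
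\[\partial_r\Phi_{Y(r)}G=\bL_X\Phi_{Y(r)}G.\]
By \eqref{E:transpose}, the restriction of each $\sB_k$ to vectors of bounded level solves a finite-dimensional homogeneous linear differential equation. So the condition that $\sB_k=0$ for all $k\neq0$ is preserved along the path. Together with the leading term $\chi^h$, this condition characterises $F_h$.
\end{proof}

In particular, the $c_k$ in \eqref{E:formal} are the coefficients of the formal expansion $G=\sum_kc_kF_{h+k}$, and they do not depend on $Y$.

\subsection{The unitary trick}

\begin{proposition}\label{P:parseval}
For all $G\in\cO_h$ and all $Y$,
\begin{equation}\label{E:parseval}
\|G\|_Y^2=\sum_k|c_k|^2N_Y(h+k)<\infty.
\end{equation}
Moreover, there is $C_Y\geq1$ such that $0<N_{Y^t}(h)\leq C_Y^{|h|}\prod_e|t_{e,1}t_{e,2}|^{2h_e}$ for all $h\in[1,\infty)^n$ and $0<|t_s|\leq1$.
\end{proposition}

\begin{proof}
Write $\Phi_YG=q^hH$, with $H$ holomorphic on $\cA^n$. Then
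\[\|G\|_Y^2=\int|H|^2\prod_e|q_e|^{2h_e-2}\,\dd\nu^{\otimes n},\]
and the integrand is bounded. The measure is invariant under the torus $\{|t_s|=1\}$. Parseval's identity on this torus and \eqref{E:taylor} show that the integral is the sum of the corresponding integrals for the polynomials $H_\bm$. By \eqref{E:formal}, $q^hH_\bm$ is the finite sum of the terms $c_k\sV_{Y,h+k}(\bu)M_\bu$ of degree $\bm$. Theorem \ref{T:schur} now gives \eqref{E:parseval}.

For $G=\chi^h$, we have $c_0=1$, so $N_{Y^t}(h)\leq\|\chi^h\|_{Y^t}^2$. By \eqref{E:scale}, the right-hand side is the integral of $|\Omega_Y\Lambda^h|^2(t\cdot A)\prod_e|t_{e,1}t_{e,2}|^{2h_e}|q_e|^{2h_e-2}$. This gives the upper bound. Positivity holds because $\sV_{Y^t,h}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:basis}]
On a round annulus, the matrix coefficients of $V_{h_e}$ satisfy
\[\sum_{u,u'}|M_{u,u'}(q_e)|^2=|q_e|^{2h_e}\prod_{j\geq1}(1-|q_e|^{2j})^{-1}.\]
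Proposition \ref{P:parseval} shows that $\|\sV_{Y,h}\|<\infty$. By Cauchy--Schwarz, $q^{-h}\cF_{Y,h}$ converges on $\D^n$, for every $Y$. Since $\Omega_Y\Lambda^h$ has no zeros, Lemma \ref{L:descent} applies to $F_h/\chi^h$ and gives $F_h\in\cO_h$. The same inequality shows that, for $r<1$ and $q\in r\D^n$,
\begin{equation}\label{E:pointwise}
|F_h(\Sigma_Y(q))|^2\leq C_{Y,r}\,N_Y(h)\prod_ed(h_e)|q_e|^{2h_e},
\end{equation}
with $C_{Y,r}$ independent of $h$.

Let $G\in\cO_h$ and $E\subset\N^n$. Combining \eqref{E:parseval} and \eqref{E:pointwise}, we have for $q\in r\D^n$
\[\Big(\sum_{k\in E}\big|c_k\,q^{-h}F_{h+k}(\Sigma_Y(q))\big|\Big)^2\leq C_{Y,r}\,\|G\|_Y^2\sum_{k\in E}\prod_ed(h_e+k_e)\,r^{2k_e}.\]
The last series converges because $d$ grows subexponentially. So the pullback of $\chi^{-h}\sum_kc_kF_{h+k}$ by $\Sigma_Y$ converges absolutely and locally uniformly on $\D^n$. Its sum has the same Taylor series as the pullback of $\chi^{-h}G$, hence is equal to it. By Lemma \ref{L:cover}, every point of $\cT/\Z^n$ is interior to some $\Sigma_Y(r\D^n)$. This proves the expansion on $\cT$.

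Finally, any locally uniformly convergent expansion of $G$ converges uniformly on a small torus $\{|\chi_e|=\epsilon\}$ near $o$. The Taylor coefficients of $\chi^{-h}G$ can then be computed term by term. They determine the $c_k$, since $F_{h+k}=\chi^{h+k}(1+\cdots)$.
\end{proof}

\section{The Plancherel formula: proofs of Theorems \ref{T:complete} and \ref{T:product}}

\subsection{Decomposition under the twists}

Let $I=(h_0,h_0+1]^n$, and write $T^j=T_1^{j_1}\cdots T_n^{j_n}$. Suppose that $G$ is holomorphic on $\cT$ and that $\sum_j|G\circ T^j|^2$ is locally integrable. Then the series
\[G_h:=\sum_{j\in\Z^n}e^{-2\pi ij\cdot h}\,G\circ T^j\]
converges in $L^2(I\times K)$ for every compact $K\subset\cT$. Along a subsequence of partial sums, it converges locally uniformly on $\cT$ for almost every $h$. So $G_h$ is holomorphic and $\chi^{-h}G_h$ descends to $\cT/\Z^n$. By the mean value inequality, $x\mapsto G_\cdot(x)$ is holomorphic with values in $L^2(I)$. For every $x\in\cT$,
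\begin{equation}\label{E:bloch}
G(x)=\int_IG_h(x)\,\dd h,\qquad\sum_j|G(T^jx)|^2=\int_I|G_h(x)|^2\dd h.
\end{equation}

Suppose in addition that $G_h\in\cO_h$ for almost every $h$. Theorem \ref{T:basis} defines $\hat G$ on $(h_0,\infty)^n$ by
\[G_h=\sum_k\hat G(h+k)F_{h+k}.\]
This function is measurable, because each coefficient is computed from finitely many Taylor coefficients of $G_h$ and of the blocks. Integrating the second identity in \eqref{E:bloch} over $\cT/\Z^n$ and using \eqref{E:parseval}, we obtain
\begin{equation}\label{E:unfold}
\int_\cT|G|^2\dd\mu_Y=\int_I\|G_h\|_Y^2\,\dd h=\int|\hat G(h)|^2N_Y(h)\,\dd h\in[0,\infty].
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:complete}]
By admissibility, $\sum_j|G\circ T^j|^2$ is locally integrable. Consider the holomorphic map $x\mapsto(\chi^{-h}G_h(x))_{h\in I}$ from $\hT\setminus D$ to $L^2(I)$. Near $o$, we have $|\chi^{-h}|^2\leq|\chi_1\cdots\chi_n|^{-2h_0-2}$ for all $h\in I$. By admissibility and \eqref{E:bloch}, the map is square-integrable for $\dd V$ near $o$, so it extends holomorphically there. By Lemma \ref{L:extend}, it extends to $\hT$. Therefore
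\begin{equation}\label{E:local}
\int_I\int_K|\chi^{-h}G_h|^2\,\dd V\,\dd h<\infty\qquad\text{for all compact }K\subset\hT,
\end{equation}
and $G_h\in\cO_h$ for almost every $h$.

The set $\Sigma_Y(\cA^n)$ is compact. The norm $\|G_h\|_Y$ is at most a constant times the supremum of $|\chi^{-h}G_h|$ over this set, uniformly in $h\in I$. By the mean value inequality and \eqref{E:local}, the quantity \eqref{E:unfold} is finite. By \eqref{E:pointwise} and Cauchy--Schwarz, $\int|\hat G(h)F_h|\dd h$ converges uniformly above each $\Sigma_Y(r\D^n)$. By Lemma \ref{L:cover}, it converges locally uniformly on $\cT$. The first identity in \eqref{E:bloch} now gives the expansion.

For uniqueness, suppose that $\int\hat G(h)F_h\,\dd h=0$, with the stated convergence. Evaluating at $T^jx$ shows that all the Fourier coefficients of the integrable function $h\mapsto\sum_k\hat G(h+k)F_{h+k}(x)$ on $I$ vanish. By Fubini, for almost every $h$, this series converges to $0$ in $L^1_{\rm loc}(\cT)$, hence locally uniformly. The uniqueness argument for Theorem \ref{T:basis} gives $\hat G=0$ almost everywhere.
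\end{proof}

\subsection{Proof of Theorem \ref{T:product}}

Part (i) follows from Proposition \ref{P:parseval} by polarisation. Part (ii) is \eqref{E:unfold}, whose finiteness has just been proved.

For (iii), Lemma \ref{L:cover} gives pants systems $Y_1,Y_2,\dots$ such that every point of $\cT/\Z^n$ is the image of a regular point of some $\Sigma_{Y_l}:\D^n\to\hT$. We let $t\in\D^n$ act by $t_{e,1}=t_e$ and $t_{e,2}=1$. With $\epsilon_l=(2C_{Y_l})^{-l}$ and $\dd\lambda(t)=\prod_e|t_e|^{-2h_0-2}\dd^2t_e$, set
\[\sigma:=\sum_l\epsilon_l\int_{(\D^\times)^n}\mu_{Y_l^t}\,\dd\lambda(t),\qquad N(h):=\sum_l\epsilon_l\int_{(\D^\times)^n}N_{Y_l^t}(h)\,\dd\lambda(t).\]
By Proposition \ref{P:parseval}, $N$ is positive and locally bounded on $(h_0,\infty)^n$. The proof of that proposition also gives $\int_{\cT/\Z^n}|\chi^h|^2\dd\sigma<\infty$ for such $h$, so $\sigma$ is a Radon measure on $\cT$.

We check that $\sigma$ is admissible. Since $d$ is subexponential, Theorem \ref{T:thickness} shows that the essential supremum of $|q|$ under $\nu$ is $1$. By compactness, the equality case of the area theorem and rotation invariance, the round annulus $1$ belongs to the support of $\nu$.

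Let $x$ be either $o$ or a point of $\cT/\Z^n$. Choose $l$ and a regular point $t_0$ with $\Sigma_{Y_l}(t_0)=x$, and a small ball $B$ around $t_0$. For $A$ near $(1,\dots,1)$, the holomorphic map $t\mapsto\Sigma_{Y_l}(t\cdot A)$ is uniformly close to $t\mapsto\Sigma_{Y_l}(t)$ on a neighbourhood of $\overline B$. Its Jacobian is then bounded on $B$, and the image of $B$ contains a fixed neighbourhood of $x$. Moreover, $|\Omega_{Y_l}|$ is bounded below and $|\chi_e(\Sigma_{Y_l}(t\cdot A))|\asymp|t_e|$. These annuli $A$ have positive probability. Integrating over them and over $t\in B$ shows that $\sigma$ dominates a positive multiple of $|\chi_1\cdots\chi_n|^{-2h_0-2}\dd V$ near $x$.

Admissibility implies that the holomorphic functions form a closed subspace of $L^2(\cT,\sigma)$. Integrating \eqref{E:plancherel} shows that $G\mapsto\hat G$ is an isometry from this subspace into $L^2(N\dd h)$.

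It remains to show that the range is dense. Let $\phi$ be bounded and measurable, with compact support in $(h_0,\infty)^n$. By \eqref{E:pointwise} and Proposition \ref{P:parseval}, the blocks $F_h$ are locally bounded on $\cT$, uniformly for $h$ in this support. So $G=\int\phi(h)F_h\,\dd h$ is holomorphic. The values $G(T^jx)$ are the Fourier coefficients of the finite sum $\sum_k\phi(h+k)F_{h+k}(x)$, $h\in I$. Hence $\sum_j|G\circ T^j|^2$ is locally bounded, and this finite sum is $G_h$. By \eqref{E:unfold}, we have $G\in L^2(\cT,\sigma)$ and $\hat G=\phi$. Such functions $\phi$ are dense in $L^2(N\dd h)$, so the isometry is onto. \qed

\end{document}
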